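\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Global V-states for the SQG equation]{Global branches of V-states for the SQG equation: overhanging instead of corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\geqslant2$ we continue the $m$-fold rotating patches of the surface quasi-geostrophic equation globally from the Rankine vortex. We obtain a connected set of smooth patches on which the arc-chord constant is unbounded. Unlike for the Euler equation, corners cannot form, and the patches cease to be star-shaped while they are still smooth. The starting point is a factorization of the symmetrized kernel through a positive universal function.
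\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the surface quasi-geostrophic (abbr. SQG) equation in the plane,
\begin{equation}\label{eq:SQG}
\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=(\partial_2\psi,-\partial_1\psi),\qquad \psi(x)=\int_{\R^2}\frac{\omega(y)}{|x-y|}\dd y ,
\end{equation}
where the usual factor $\frac1{2\pi}$ has been absorbed in the unit of time. It describes the surface temperature of a rapidly rotating stratified fluid \cite{HPGS}, and it is a classical two-dimensional analogue of the 3D Euler equations \cite{CMT}. Replacing the kernel by $|x|^{-\beta}$, $0<\beta<2$, gives the generalized SQG (abbr. gSQG) family, whose endpoint $\beta\to0$ is the 2D Euler equation.

Patch solutions $\omega(t)=\one_{D_t}$ exist locally in time for smooth initial boundaries \cite{Rod,Gan}. Besides the smoothness of the boundary, this theory has to control the \emph{arc-chord constant}
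\[
\Lambda(D)\triangleq\sup_{x\ne y\in\partial D}\frac{\text{length of the shorter arc of $\partial D$ from $x$ to $y$}}{|x-y|}.
\]
The simplest patches which exist for all time are the \emph{V-states} $D_t=e^{i\Omega t}D$. A Jordan domain $D$ is a V-state with angular velocity $\Omega$ when
\begin{equation}\label{eq:V}
\psi_D+\tfrac\Omega2|x|^2\ \text{ is constant on }\partial D,\qquad \psi_D\triangleq|\cdot|^{-1}*\one_D .
\end{equation}
Let us recall what is known about the V-states which bifurcate from the disc.
\begin{enumerate}[$\triangleright$]
\item \emph{Euler equation.} The $m$-fold branches were computed by Deem and Zabusky \cite{DZ} and constructed near the disc in \cite{Bur,HMV}. For $m\geqslant3$, the computations of \cite{WOZ,Ove} show star-shaped patches converging to a limiting V-state with right-angle corners. Hassainia, Masmoudi and Wheeler \cite{HMW} continued the branches globally as polar graphs, until the relative angular velocity of the fluid on the boundary becomes arbitrarily small. Wang, Zhang and Zhou \cite{WZZ} proved that the singular points of Lipschitz V-states are right angles. Recently Huang, Tong and Zheng \cite{HTZ} constructed V-states with such corners.
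\item \emph{SQG and gSQG equations.} Local branches were obtained by Hassainia and Hmidi \cite{HH} for $\beta<1$, and by Castro, C\'ordoba and G\'omez-Serrano \cite{CCG1,CCG2} for $\beta\geqslant1$. Numerical experiments on limiting V-states for $\beta<1$ are reported in \cite{DHH}.
\item \emph{General kernels.} Hmidi, Xue and Xue \cite{HXX} unified the local theory for completely monotone kernels which are less singular than the SQG kernel.
\end{enumerate}
We refer to \cite{Gar,Hmi} for recent surveys. The nature of the singular limits of V-states is among the open problems listed in \cite[Section 8.3]{Hmi}. For the SQG equation, to our knowledge, the branches have only been constructed near the disc, and it was not known whether they behave like those of the Euler equation.

Our purpose is to construct the SQG branches globally and to answer this question in the negative. Polar graphs will not suffice, so we describe a curve by the angle $\varphi$ from the radial direction to its normal. Fix $m\geqslant2$, and let $\mathbf X$ be the space of continuous, odd, $\frac{2\pi}m$-periodic functions. If $\varphi\in\mathbf X$ and $\cos\varphi$ has a positive mean value $1/\ell$, we set
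\begin{equation}\label{eq:z}
z_\varphi(s)\triangleq\exp\Big(i\ell\int_0^se^{i\varphi(\sigma)}\dd\sigma\Big),\qquad s\in\R/2\pi\Z .
\end{equation}
When moreover $0\leqslant\varphi\leqslant\pi$ on $[0,\frac\pi m]$ and $z_\varphi$ is injective, we call the enclosed domain $D_\varphi$ \emph{admissible}. Such a domain has the symmetries of a regular $m$-gon, and the radius $|z_\varphi|$ decreases from $1$ along each half-period. The boundary may overhang. The unit disc corresponds to $\varphi=0$.

\begin{theorem}\label{thm:branch}
For every $m\geqslant2$ there is a set $\mathscr C_m$ of pairs $(\varphi,\Omega)$, connected in $C^\infty\times\R$, with the following properties.
\begin{enumerate}[(1)]
\item Each $D_\varphi$ is an admissible V-state of \eqref{eq:SQG} with angular velocity $\Omega$, and $\Omega$ is bounded on $\mathscr C_m$.
\item $\mathscr C_m$ contains exactly one point with $\varphi=0$, at which
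\[
\Omega=\Omega_m\triangleq\sum_{k=2}^m\frac4{2k-1}.
\]
\item The arc-chord constant $\Lambda(D_\varphi)$ takes every value in $[\frac\pi2,\infty)$ on $\mathscr C_m$.
\item On $\mathscr C_m$, each norm $\|\varphi\|_{C^k}$ is bounded in terms of $k$, $m$ and an upper bound for $\Lambda(D_\varphi)$.
\end{enumerate}
\end{theorem}

The second result shows that the branch leaves the class of polar graphs before any singularity appears.

\begin{theorem}\label{thm:star}
For every $m\geqslant2$ there is $\Lambda_m<\infty$ such that every star-shaped admissible V-state of \eqref{eq:SQG} satisfies $\Lambda(D)\leqslant\Lambda_m$. Consequently, the star-shaped patches in $\mathscr C_m$ are uniformly smooth, and $\mathscr C_m$ contains smooth simply connected V-states which are not star-shaped with respect to any point.
\end{theorem}

The third result excludes corners without any assumption of symmetry or monotonicity. It also shows that SQG is the first member of the gSQG family for which no angle is available.

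\begin{theorem}\label{thm:corner}
\leavevmode
\begin{enumerate}[(1)]
\item If a Lipschitz Jordan domain is a V-state of \eqref{eq:SQG}, then its boundary is of class $C^1$.
\item Suppose that the boundary of a V-state for the kernel $|x|^{-\beta}$, $0<\beta<2$, consists near some point of two $C^1$ arcs meeting at an angle $\alpha\in(0,\pi)$. Then $\beta<1$, and $\alpha$ is the unique solution in $(0,\frac\pi2)$ of
\begin{equation}\label{eq:angle}
(1-\beta)\int_0^{\cot\alpha}\frac{\dd u}{(1+u^2)^{\beta/2}}=\beta\int_0^\infty\frac{\dd u}{(1+u^2)^{1+\beta/2}}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The solution of \eqref{eq:angle} tends to $\frac\pi2$ as $\beta\to0$ and to $0$ as $\beta\to1$. It is only a necessary condition. We do not prove that $\mathscr C_m$ is a curve, and we do not identify the limiting shape as $\Lambda\to\infty$.
\end{remark}

The idea which makes the continuation possible comes from \cite{HXX}. There, Bernstein's theorem expresses the spectrum at the disc as the integral of a universal function against a positive measure, and a comparison principle gives the sign and the monotonicity of that function. We apply these two steps to the kernel itself, after folding it by the symmetry group (Lemma \ref{lem:fold}). The resulting positivity is valid at any amplitude. It is insensitive to the measure, so we may damp the measure and replace $|x|^{-1}$ by the smooth kernel $(|x|^2+\delta^2)^{-1/2}$. For this kernel, V-states are the fixed points of a compact map of a cone.

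The first difficulty is to obtain estimates independent of $\delta$. We follow the velocity at a boundary point from large scales to small ones. Once it is large, the boundary is flat at the current scale, and this makes it larger at the next scale. The monotonicity of the radius starts this process. The second difficulty concerns Theorem \ref{thm:star}, where we must exclude thin spikes and a collapse at the origin. The collapse is ruled out by a second use of the factorization, together with the inequality $\frac{28}9<\pi$.

Several other ingredients have precedents. The use of a cone of angle functions goes back to water waves \cite{KN}. Complete monotonicity was used to preserve a nodal property along a global branch by Ehrnstr\"om and Wahl\'en \cite{EW}, and the monotonicity of the radius is the nodal property of \cite{HMW}. Our analysis across scales is in the spirit of Andersson, Shahgholian and Weiss \cite{ASW}. Testing \eqref{eq:V} with divergence-free fields is borrowed from \cite{GPSY,Park}.

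Section \ref{sec:fact} contains the factorization and a bound on the angular velocity. The regularity estimates are proved in Section \ref{sec:scales}, and star-shaped V-states are analyzed in Section \ref{sec:star}. The theorems are deduced in Section \ref{sec:proofs}. The results quoted from the literature are stated in Section \ref{sec:tools}.

\smallskip
\noindent\textbf{Notation.}
\begin{enumerate}[$\bullet$]
\item We identify $\R^2$ with $\mathbb C$ and write $x=re^{i\theta}$. The scalar product is $x\cdot y$, the unit disc is $\D$, and the outer unit normal is $\nu$.
\item $\Sigma\triangleq\{r>0,\ 0<\theta<\frac\pi m\}$, and $\mathfrak G$ is the group of order $2m$ generated by the reflections in the sides of $\Sigma$.
\item The positive constants $C,c$ may depend on $m$ and may vary from one formula to the next.
\end{enumerate}

\section{Rotating patches and kernel factorization}\label{sec:fact}

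We first describe admissible domains and the regularized problem. We then prove the positivity property, and finally bound the angular velocity.

\subsection{Boundary equation}
Let $D=D_\varphi$ be admissible and $z=z_\varphi$. We have $z(-s)=\overline{z(s)}$ and $z(s+\frac{2\pi}m)=e^{2\pi i/m}z(s)$. The curve winds once around the origin, and $\nu=e^{i\varphi}z/|z|$. By injectivity, $z(s)$ is fixed by a reflection of $\mathfrak G$ only when $s\in\frac\pi m\Z$. We call these points \emph{vertices}. It follows that the arc $\Gamma\triangleq z((0,\frac\pi m))$ lies in $\Sigma$. Along $\Gamma$ the radius is non-increasing, from $1$ to $\rho\triangleq|z(\frac\pi m)|$. Hence $\rho\D\subset D\subset\D$, and $\rho<1$ unless $\varphi=0$. The vertices of radius $1$ and $\rho$ are called \emph{crests} and \emph{troughs}.

Both arcs joining two consecutive troughs contain a crest, so $1-\rho\leqslant\Lambda(D)\rho$. The perimeter lies between $2\pi\ell\rho$ and $4\Lambda(D)$. Therefore
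\begin{equation}\label{eq:geom}
\rho\geqslant\frac1{1+\Lambda(D)},\qquad 1\leqslant\ell\leqslant\Lambda(D)\big(1+\Lambda(D)\big).
\end{equation}
The distribution $\partial_\theta\one_D$ is the arclength measure on $\partial D$ multiplied by $-ix\cdot\nu=-|x|\sin\varphi$. It is non-positive in $\Sigma$. Thus, up to a null set,
\begin{equation}\label{eq:Theta}
D\cap\Sigma=\{re^{i\theta}:0<\theta<\Theta(r)\},
\end{equation}
where $\Theta=\frac\pi m$ on $[0,\rho]$, $0<\Theta<\frac\pi m$ on $(\rho,1)$, and $\Theta=0$ on $(1,\infty)$.

For $h\geqslant0$, a bounded domain $D$ and $\Omega\in\R$, define
\[
K_h(x)\triangleq(|x|^2+h^2)^{-1/2},\qquad\psi^h\triangleq K_h*\one_D,\qquad\Psi^h\triangleq\psi^h+\tfrac\Omega2|x|^2 .
\]
When $h>0$ and $\partial D$ is a rectifiable Jordan curve, we also set
\begin{equation}\label{eq:W}
W_h(x)\triangleq-\nabla\Psi^h(x)=\int_{\partial D}K_h(x-y)\nu(y)\dd s(y)-\Omega x .
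\end{equation}
For $0\leqslant\delta\leqslant1$ we say that $(D,\Omega)$ is a \emph{$\delta$-state} if $\Psi^\delta$ is constant on $\partial D$. The $0$-states are the V-states. If $\delta>0$ and $W_\delta$ is a positive multiple of $\nu$ at each point of $\partial D$, the $\delta$-state is called \emph{regular}. Its boundary is then $C^\infty$, by the implicit function theorem. We shall need the numbers
\[
\lambda_n^\delta\triangleq\int_0^{2\pi}K_\delta(1-e^{i\eta})\cos(n\eta)\dd\eta .
\]
As $\delta\to0$ we have $\lambda^\delta_1\to\infty$ and
\begin{equation}\label{eq:Om}
\lambda_1^\delta-\lambda_m^\delta\to\int_0^{2\pi}\frac{\cos\eta-\cos m\eta}{2\sin(\eta/2)}\dd\eta=\sum_{k=2}^m\int_0^{2\pi}\sin\big((k-\tfrac12)\eta\big)\dd\eta=\Omega_m .
\end{equation}

\subsection{Kernel factorization}
The kernel $K_h$ is a completely monotone function of $|x|^2$, with Bernstein representation
\[
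K_h(x)=\int_0^\infty e^{-t|x|^2}\dd\mu_h(t),\qquad\dd\mu_h(t)=\frac{e^{-th^2}}{\sqrt{\pi t}}\dd t .
\]
Its antisymmetrization under $\mathfrak G$ therefore factorizes as
\begin{equation}\label{eq:fact}
G_h(x,y)\triangleq\sum_{g\in\mathfrak G}\det(g)K_h(x-gy)=\int_0^\infty\mathcal G_t(x,y)\dd\mu_h(t),
\end{equation}
where the function $\mathcal G_t(x,y)\triangleq\sum_{g}\det(g)e^{-t|x-gy|^2}$ does not depend on the kernel.

\begin{lemma}\label{lem:fold}
Let $h\geqslant0$. Then $\mathcal G_t(x,y)\geqslant0$ and $G_h(x,y)>0$ for all distinct $x,y\in\Sigma$. Moreover, for distinct $r,r'>0$, the even and $\frac{2\pi}m$-periodic function
\[
F_{r,r'}(\alpha)\triangleq\sum_{j=0}^{m-1}K_h\big(r-r'e^{i(\alpha+2\pi j/m)}\big)
\]
is strictly decreasing on $[0,\frac\pi m]$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:fold}]
Let $0\leqslant f\in C_c(\Sigma)$. The bounded solution of the heat equation in $\R^2$ with initial datum $\sum_g\det(g)f\circ g$ is odd under each reflection of $\mathfrak G$. It thus vanishes on $\partial\Sigma$, and by the comparison principle it is non-negative in $\Sigma$. At time $\frac1{4t}$ it equals $\frac t\pi\int_\Sigma\mathcal G_t(x,y)f(y)\dd y$. As $f$ is arbitrary, $\mathcal G_t\geqslant0$.

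For $g\ne\mathrm{id}$ we have $|x-gy|>|x-y|$, so $\mathcal G_t(x,y)>0$ for large $t$. Then \eqref{eq:fact} gives $G_h>0$. Finally,
\begin{equation}\label{eq:GF}
G_h(re^{i\theta},r'e^{i\theta'})=F_{r,r'}(\theta-\theta')-F_{r,r'}(\theta+\theta').
\end{equation}
Given $0\leqslant a<b\leqslant\frac\pi m$, the choice $\theta=\frac{a+b}2$, $\theta'=\frac{b-a}2$ yields $F_{r,r'}(a)>F_{r,r'}(b)$.
\end{proof}

\begin{corollary}\label{cor:mono}
Let $D\ne\D$ be admissible, $h\geqslant0$ and $r>0$. Then $\theta\mapsto\psi^h(re^{i\theta})$ is strictly decreasing on $[0,\frac\pi m]$. If $D$ is a V-state, then $\overline\Gamma$ is the graph $\theta=\Theta(r)$ of a continuous function on $[\rho,1]$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:mono}]
By \eqref{eq:Theta},
\begin{equation}\label{eq:psiF}
\psi^h(re^{i\theta})=\int_0^\infty\int_{-\Theta(r')}^{\Theta(r')}F_{r,r'}(\theta-\alpha)\dd\alpha\,r'\dd r' .
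\end{equation}
By \eqref{eq:GF}, the $\theta$-derivative of the inner integral is $-G_h(re^{i\theta},r'e^{i\Theta(r')})$. It is negative for $\rho<r'<1$ and zero for $r'\notin[\rho,1]$. This proves the first claim. If $D$ is a V-state, it follows that the radius is injective on the compact arc $\overline\Gamma$, which gives the second claim.
\end{proof}

\subsection{The angular velocity}

\begin{lemma}\label{lem:Omega}
There is $M_0=M_0(m)$ such that every admissible $\delta$-state with $D\ne\D$ and $0\leqslant\delta\leqslant1$ satisfies $|\Omega|\leqslant M_0$. Along any sequence of such states with $\delta\to0$ and $\rho\to1$, we have $\Omega\to\Omega_m$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:Omega}]
Comparing a crest and a trough gives $\frac12|\Omega|(1-\rho^2)\leqslant\sup\psi^\delta\leqslant2\pi$. We may therefore assume $\rho\geqslant\frac12$. The field $\xi(x)\triangleq\bar x^{m-1}$ is divergence-free, and $\xi\cdot x=r^m\cos m\theta$. Put
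\[
k_\delta(x,y)\triangleq-\big(\xi(x)-\xi(y)\big)\cdot\nabla K_\delta(x-y).
\]
This kernel is symmetric and bounded by $C/|x-y|$ on $\D\times\D$. The divergence theorem gives $\int_{\partial D}\psi^\delta\xi\cdot\nu=-\frac12\iint_{D\times D}k_\delta$ for $\delta>0$, and by passing to the limit also for $\delta=0$. Since $\int_{\partial D}\Psi^\delta\xi\cdot\nu=0$, we obtain
\[
\Omega\int_D\xi\cdot x\dd x=\frac12\iint_{D\times D}k_\delta .
\]
Let $D^\circ\triangleq\{x:\Theta(|x|)>\frac\pi{2m}\}$. Both integrals vanish if $D$ is replaced by this radial set, because the rotation by $\frac\pi m$ changes the sign of the integrands. With $g\triangleq\one_D-\one_{D^\circ}\neq 0$, we deduce
\begin{equation}\label{eq:test}
\Omega\int g\,\xi\cdot y\dd y=\int gH\dd y,\qquad H(y)\triangleq\frac12\int(\one_D+\one_{D^\circ})(x)\,k_\delta(x,y)\dd x .
\end{equation}
The function $g$ is supported in $\rho\leqslant r\leqslant1$. Within $\Sigma$, on the circle of radius $r$, it equals $\one_{(0,\Theta)}$ if $\Theta\leqslant\frac\pi{2m}$, and $-\one_{(\Theta,\pi/m)}$ otherwise. Hence $\int g\,\xi\cdot y\geqslant\frac2\pi\rho^m\|g\|_{L^1}$. Since $|H|\leqslant C$, the first claim follows.

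The function $H_\delta(y)\triangleq\int_\D k_\delta(x,y)\dd x$ is continuous in $(y,\delta)\in\overline\D\times[0,1]$, and $H-H_\delta\to0$ uniformly as $\rho\to1$. For $|y|=1$ and $\delta>0$,
\[
H_\delta(y)=-\int_{\partial\D}\big(\xi(x)-\xi(y)\big)\cdot x\,K_\delta(x-y)\dd s(x)=(\lambda_1^\delta-\lambda_m^\delta)\,\xi(y)\cdot y .
\]
By \eqref{eq:Om}, $H-\Omega_m\xi\cdot y\to0$ uniformly on the support of $g$. Now \eqref{eq:test} gives the second claim.
\end{proof}

\section{Analysis of the velocity across scales}\label{sec:scales}

We show here that the arc-chord constant controls the regularity. Throughout the section $D$ is a Jordan domain with
\begin{equation}\label{eq:H}
D\subset M\D,\qquad\operatorname{diam}D\geqslant1,\qquad\Lambda(D)\leqslant M,\qquad|\Omega|\leqslant M,
\end{equation}
and constants may depend on $M$. We write $e_h\triangleq W_h/|W_h|$. Since $\|\nabla^2K_h\|_{L^1}=C/h$,
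\begin{equation}\label{eq:DW}
|\nabla W_h|\leqslant C/h\qquad\text{for }0<h\leqslant1 .
\end{equation}
With $p(\zeta)\triangleq(1+|\zeta|^2)^{-3/2}$, differentiation of \eqref{eq:W} gives
\begin{equation}\label{eq:N}
N_h(x)\triangleq-h\partial_hW_h(x)=\int_{\partial D}\frac1hp\Big(\frac{y-x}h\Big)\nu(y)\dd s(y)=\int_{(D-x)/h}\nabla p(\zeta)\dd\zeta .
\end{equation}
The last integral is bounded. Over a half-plane $\{\zeta\cdot e<0\}$, with $|e|=1$, its value is $2e$.

\subsection{Persistence of a large velocity}

\begin{lemma}\label{lem:growth}
There is $A=A(M)$ with the following property. Let $(D,\Omega)$ be a $\delta$-state satisfying \eqref{eq:H}, let $x\in\partial D$, and let $h_0\in(0,1]$ with $h_0\geqslant\delta\geqslant0$. If $\sup_{h_0\leqslant h\leqslant1}|W_h(x)|\geqslant A$, then for all $\delta\leqslant h'\leqslant h\leqslant h_0$ with $h'>0$,
\[
|W_h(x)|\geqslant1+\log\frac{h_0}h,\qquad|e_h(x)-e_{h'}(x)|\leqslant\frac C{1+\log(h_0/h)} .
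\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:growth}]
Let $\delta\leqslant h\leqslant1$, $h>0$. We have $0\leqslant\Psi^\delta-\Psi^h\leqslant\int_{\R^2}(K_\delta-K_h)=2\pi(h-\delta)$. Taylor's formula and \eqref{eq:DW} then yield
\begin{equation}\label{eq:flat}
|W_h(x)\cdot(y-x)|\leqslant C_1\big(h+h^{-1}|y-x|^2\big)\qquad\text{for all }y\in\partial D .
\end{equation}
Put $\eta=C_1/|W_h(x)|$ and $e=e_h(x)$. By \eqref{eq:flat}, the boundary of $D'\triangleq(D-x)/h$ lies in
\[
Z\triangleq\{\zeta:|\zeta\cdot e|\leqslant\eta(1+|\zeta|^2)\}.
\]
For $\eta<\frac12$ the complement of $Z$ consists of two open discs, one on each side of the line $\zeta\cdot e=0$. Each of them is contained either in $D'$ or in its exterior. By Lemma \ref{lem:ca}-(1), both $D'$ and its exterior contain a disc of radius $\kappa$ inside $\D$. If $2\eta<\kappa$, neither of these small discs fits into $Z$. So one of the two large discs lies in $D'$, and the other in its exterior.

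The circle of radius $t$ meets $Z$ in a set of length at most $C\eta(1+t^2)$. Hence $\int_Z|\nabla p|\leqslant C\eta$. By \eqref{eq:N} there is $A\geqslant1$ such that, for one choice of the sign,
\begin{equation}\label{eq:pm}
|W_h(x)|\geqslant A\quad\Longrightarrow\quad|N_h(x)\mp2e_h(x)|\leqslant\frac{C}{|W_h(x)|}\leqslant1 .
\end{equation}
We enlarge $A$ so that $|W_1|<A$ on $\partial D$.

In the variable $\tau=\log\frac1h$ we have
\[
\partial_\tau|W_h|=N_h\cdot e_h,\qquad\partial_\tau e_h=\frac{N_h-(N_h\cdot e_h)e_h}{|W_h|}.
\]
At the first $\tau$ for which $|W_h(x)|=A$, we have $h\geqslant h_0$ and $N_h\cdot e_h\geqslant0$. By \eqref{eq:pm}, $|N_h\cdot e_h|\geqslant1$ whenever $|W_h|\geqslant A$. By continuity, $\partial_\tau|W_h|\geqslant1$ from that moment on, as long as $h\geqslant\delta$. This is the first estimate. Integrating $|\partial_\tau e_h|\leqslant C|W_h|^{-2}$ gives the second.
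\end{proof}

\subsection{Onset of a large velocity}
The next lemma is geometric and does not use the equation.

\begin{lemma}\label{lem:onset}
For all $A$ and $M$ there is $h_0\in(0,1]$ such that, if $D$ is admissible and \eqref{eq:H} holds, then $\sup_{h_0\leqslant h\leqslant1}|W_h(x)|\geqslant A$ for every $x\in\partial D$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:onset}]
We first claim that there are $c,h_1>0$ such that $N_h(v)\cdot\nu(v)\geqslant c$ for every vertex $v$ and every $h\leqslant h_1$. Otherwise we apply Lemma \ref{lem:ca}-(2) to a sequence of counterexamples, rotated so that $\nu(v)=e$ is fixed. We obtain a limit $D_\infty$ with $\int_{D_\infty}\partial_ep\leqslant0$. Both $D_\infty$ and its complement have positive measure, and $\partial_ep$ has the sign of $-\zeta\cdot e$. At a crest, $D\subset\D$ gives $D_\infty\subset\{\zeta\cdot e\leqslant0\}$, so the integral is positive. At a trough, $\rho\D\subset D$ and \eqref{eq:geom} give $\R^2\setminus D_\infty\subset\{\zeta\cdot e\geqslant0\}$. Since $\int_{\R^2}\partial_ep=0$, the integral is again positive. This proves the claim, and hence
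\begin{equation}\label{eq:vertex}
|W_h(v)|\geqslant c\log\tfrac1h-C .
\end{equation}

Suppose now that the lemma fails. Then there are $D_n$, $\Omega_n$ and $x_n\in\overline{\Gamma_n}$ with $|W_h(x_n)|\leqslant A$ for $\frac1n\leqslant h\leqslant1$. Let $d_n$ be the distance from $x_n$ to the vertices. Using \eqref{eq:vertex} and \eqref{eq:DW} with $h=\max(d_n,\frac1n)$, we see that $d_n\geqslant d>0$ for large $n$. Then the points of $\partial D_n$ at distance less than $d/M$ from $x_n$ belong to $\Gamma_n$, where $iy\cdot\nu(y)\geqslant0$. Set
\[
b_n(h)\triangleq\int_{\Gamma_n}\frac1hp\Big(\frac{y-x_n}h\Big)\,iy\cdot\nu(y)\dd s(y)\geqslant0 .
\]
The arc-chord bound gives $\int_{\partial D_n}h^{-1}p(\frac{y-x_n}h)|y-x_n|\dd s\leqslant Ch$. Therefore $ix_n\cdot N_h(x_n)=b_n(h)+O(h)$. Integrating in $\dd h/h$ and using the bound on $W_h(x_n)$, we find $\int_{1/n}^1b_n(h)\frac{\dd h}h\leqslant C$. We can thus choose $h_n\in[n^{-1/2},n^{-1/4}]$ with $b_n(h_n)\to0$.

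Along a subsequence, $D_n'\triangleq(D_n-x_n)/h_n$ converges to a domain $D_\infty$ as in Lemma \ref{lem:ca}-(2), and $ix_n\to a\ne0$. For $\chi\in C_c^1(\R^2)$, the divergence theorem gives
\[
\Big|\int_{D_n'}ix_n\cdot\nabla\chi\Big|\leqslant C_\chi\big(b_n(h_n)+h_n\big)\to0 .
\]
So $\one_{D_\infty}$ is invariant under translations in the direction $a$. The same holds for $\partial D_\infty$, which is the intersection of the supports of $\one_{D_\infty}$ and $1-\one_{D_\infty}$. Since $\partial D_\infty$ is a bi-Lipschitz image of a line and contains $0$, it is the line $\R a$. Thus $D_\infty$ is a half-plane, with normal $e$ say. For every $L>1$, \eqref{eq:N} now gives
\[
W_{h_n/L}(x_n)-W_{h_n}(x_n)=\int_{1/L}^1N_{th_n}(x_n)\frac{\dd t}t\to2e\log L .
\]
The left-hand side is bounded by $2A$, which is a contradiction when $\log L>A$.
\end{proof}

\subsection{Uniform regularity}

\begin{proposition}\label{prop:reg}
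For all $M$ and $k\geqslant1$ there are $\delta_k>0$ and $C_k$ with the following property. Every admissible regular $\delta$-state satisfying \eqref{eq:H}, with $0<\delta\leqslant\delta_k$, obeys
\[
|W_\delta|\geqslant1\ \text{ on }\partial D,\qquad\|\varphi\|_{C^k}\leqslant C_k .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
The first bound follows from Lemmas \ref{lem:growth} and \ref{lem:onset}. We have $e_\delta=\nu$ on $\partial D$. If $x,y\in\partial D$ and $\max(\delta,|x-y|)\leqslant h\leqslant h_0$, these lemmas and \eqref{eq:DW} give
\[
|\nu(x)-\nu(y)|\leqslant|\nu(x)-e_h(x)|+|e_h(x)-e_h(y)|+|e_h(y)-\nu(y)|\leqslant\frac C{1+\log(h_0/h)} .
\]
So there is $\sigma_0\in(0,1)$ such that $\nu(x)\cdot\nu(y)\geqslant\frac12$ whenever $\delta\leqslant\sigma_0$ and $|x-y|\leqslant\sigma_0$.

Let $X(s)$ parametrize $\partial D$ by arclength, with period $2P$, and write $\nu=e^{i\vartheta(s)}$, $X'=ie^{i\vartheta}$. Denote $[f]\triangleq f(s+\sigma)-f(s)$. The equation $W_\delta(X)\cdot X'=0$ reads
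\begin{equation}\label{eq:angleeq}
\int_{-P}^PK_\delta([X])\sin[\vartheta]\dd\sigma=\Omega X\cdot X' ,
\end{equation}
and $|\sigma|/M\leqslant|[X]|\leqslant|\sigma|$. Put $Q_n\triangleq\|\vartheta^{(n)}\|_{L^\infty}$. We argue by induction on $n\geqslant1$, assuming that $Q_1,\dots,Q_{n-1}$ are bounded. We claim that $n$ differentiations of \eqref{eq:angleeq} in $s$ give
\begin{equation}\label{eq:diffn}
\Big|\int_{-P}^PK_\delta([X])\cos[\vartheta]\,[\vartheta^{(n)}]\dd\sigma\Big|\leqslant C(1+Q_n).
\end{equation}
The derivative of the right-hand side of \eqref{eq:angleeq} obeys this bound. Recall that $|\nabla^jK_\delta([X])|\leqslant C_j|\sigma|^{-1-j}$.

If $n=1$, the only other term is at most $C\int\sigma^{-2}\min(1,Q_1|\sigma|)^2\dd\sigma\leqslant CQ_1$.

If $n\geqslant2$, we have $|[X^{(j)}]|\leqslant C(1+Q_j)|\sigma|$ for $1\leqslant j\leqslant n$. Hence $\partial_s^j\big(K_\delta([X])\big)$ is bounded by $C/|\sigma|$ for $j<n$, and by $C(1+Q_n)/|\sigma|$ for $j=n$. The latter derivative is multiplied by $\sin[\vartheta]=O(|\sigma|)$. The functions $\partial_s^j\sin[\vartheta]$ with $j<n$, and $\partial_s^n\sin[\vartheta]-\cos[\vartheta]\,[\vartheta^{(n)}]$, are bounded by $C(1+Q_n)|\sigma|$. Leibniz' rule gives \eqref{eq:diffn}.

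Choose $s$ with $\vartheta^{(n)}(s)=\pm Q_n$. Then $\mp[\vartheta^{(n)}]=Q_n\mp\vartheta^{(n)}(s+\sigma)$ is non-negative. The region $|\sigma|\geqslant\sigma_0$ contributes at most $CQ_n$ to \eqref{eq:diffn}, while $\cos[\vartheta]\geqslant\frac12$ for $|\sigma|\leqslant\sigma_0$. Also $K_\delta([X])\geqslant\frac1{2|\sigma|}$ for $|\sigma|\geqslant\delta$. For $\delta\leqslant\sigma_1<\sigma_0$ we therefore obtain, after an integration by parts,
\[
C(1+Q_n)\geqslant\int_{\sigma_1}^{\sigma_0}\frac{Q_n\mp\vartheta^{(n)}(s+\sigma)}\sigma\dd\sigma\geqslant Q_n\log\frac{\sigma_0}{\sigma_1}-\frac C{\sigma_1}.
\]
Here we used that $[\vartheta^{(n-1)}]$ is bounded for $|\sigma|\leqslant\sigma_0$. The constant $C$ does not depend on $\sigma_1$. Fixing $\sigma_1$ small, we get a bound for $Q_n$, valid for all $\delta\leqslant\sigma_1$.

Finally, $\varphi=\vartheta-\arg X$, and the parametrization \eqref{eq:z} has speed $\ell|z|$. The bounds on $\varphi$ thus follow from \eqref{eq:geom}.
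\end{proof}

\section{Analysis of star-shaped V-states}\label{sec:star}

In this section $D\ne\D$ is a star-shaped admissible V-state. The set of its star centres is convex and invariant under $\mathfrak G$, so it contains the origin. Hence the continuous function $\Theta$ of Corollary \ref{cor:mono} is non-increasing. Constants depend only on $m$.

\subsection{Absence of thin spikes}
For $0\leqslant y\leqslant\log\frac1\rho$, let $f(y)\triangleq\Theta(e^{-y})$ in the case of a crest, and $f(y)\triangleq\frac\pi m-\Theta(\rho e^y)$ in the case of a trough. This is the angular half-width at depth $y$ from the vertex. It is continuous and non-decreasing. Since $\varphi$ vanishes at the vertices, $f(y)/y\to\infty$ as $y\to0$.

\begin{lemma}\label{lem:spike}
There is $\varepsilon_0>0$ such that, in both cases, $f(Y)\geqslant\varepsilon_0Y$ for $0<Y\leqslant\min(\frac1m,\log\frac1\rho)$.
\end{lemma}

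\begin{proof}[Proof of Lemma \ref{lem:spike}]
Assume that $f(Y)\leqslant\varepsilon Y$ with $\varepsilon$ small. Rotate and dilate so that the vertex becomes the point $1$. This multiplies $\Omega$ by $1$ or by $\rho$, so we still have $|\Omega|\leqslant M_0$. We use the coordinates $x=e^{\varsigma y+iu}$, with $\varsigma=-1$ at a crest and $\varsigma=1$ at a trough. Define
\[
E\triangleq\{0<y<Y,\ |u|<f(y)\},\qquad P_y\triangleq e^{\varsigma y+if(y)}\in\partial D .
\]
Let $a\triangleq\frac1{100}$, and let $y_1$ be the largest $y\in(0,Y)$ with $f(y)=ay$. Then $y_1\leqslant100\varepsilon Y$, and $f(y)\leqslant ay$ on $[y_1,Y]$. We estimate $\psi_E(P_{y_1})-\psi_E(1)$ in two ways.

\emph{Upper bound.} The function $\one_D+\varsigma\one_E$ takes values in $[0,1]$ and is almost everywhere constant on the disc $|x-1|<Y/2$. Hence
\[
\Phi\triangleq\psi_D+\varsigma\psi_E+\tfrac\Omega2|x|^2
\]
satisfies $|\nabla^2\Phi|\leqslant C/Y$ for $|x-1|<Y/4$. By symmetry, $\nabla\Phi(1)$ is a real number $B$. If $f(y)\leqslant y\leqslant Y/10$, then $\frac y2\leqslant|\operatorname{Re}P_y-1|\leqslant2y$, and \eqref{eq:V} gives
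\begin{equation}\label{eq:spike}
\big|\varsigma\big(\psi_E(P_y)-\psi_E(1)\big)-B(\operatorname{Re}P_y-1)\big|\leqslant Cy^2/Y .
\end{equation}
We also have $0\leqslant\psi_E\leqslant2\sqrt{\pi|E|}\leqslant C\sqrt\varepsilon\,Y$. Taking $y=\varepsilon^{1/4}Y$ in \eqref{eq:spike}, we find $|B|\leqslant C\varepsilon^{1/4}$. Taking next $y=y_1$, we obtain
\begin{equation}\label{eq:upper}
\psi_E(P_{y_1})-\psi_E(1)\leqslant C\varepsilon^{1/4}y_1 .
\end{equation}

\emph{Lower bound.} If $x\in E$ and $y\geqslant2y_1$, then $|u|\leqslant ay$. The vectors $x-1$ and $P_{y_1}-1$ then make an angle less than $\frac\pi3$, and the first is longer. So $|x-P_{y_1}|\leqslant|x-1|$, and this part of $E$ gives a non-negative contribution. On the rest of $E$, the coordinates $(u,y)$ distort lengths by a factor $1+O(y_1)$. Rescaling them by $y_1$, we get
\[
\frac{\psi_E(P_{y_1})-\psi_E(1)}{y_1}\geqslant\int_{E'}\Big(\frac1{|\zeta-P|}-\frac1{|\zeta|}\Big)\dd\zeta-Cy_1,
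\]
where $\zeta=(u,y)$, $P=(a,1)$ and $E'=\{0<y<2,\ |u|<f(y_1y)/y_1\}$.

The points of $E'$ with $|u|\geqslant a$ satisfy $y\geqslant1$ and $|u|\leqslant ay$, so they are closer to $P$ than to $0$. For $|u|<a$, the monotonicity of $f$ shows that the vertical section of $E'$ is an interval $(d,2)$ with $d\leqslant1$. Let $I(u)$ be the integral over this section. We use $|u-a|\leqslant2a$ and $\log(2t)\leqslant\operatorname{arsinh}t\leqslant\log(2t+1)$. If $d\geqslant\frac12$, then $I(u)\geqslant\log\frac1a-\log4$. If $d\leqslant\frac12$, then
\[
I(u)\geqslant\log\frac1a+\log\frac1{2a}-\log\frac5{|u|}=\log\frac{|u|}{10a^2}.
\]
The last bound thus holds in both cases, and $\int_{-a}^aI(u)\dd u\geqslant2a(\log10-1)>2a$. This contradicts \eqref{eq:upper} if $\varepsilon$ is small enough.
\end{proof}

\subsection{Absence of collapse at the origin}

\begin{lemma}\label{lem:core}
There is $\rho_0>0$ such that $\rho\geqslant\rho_0$.
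\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:core}]
\emph{Step 1: a limiting equation.} Take $h=0$ in Lemma \ref{lem:fold}. Let $\overline F_{r,r'}$ be the mean value of $F_{r,r'}$, and set
\[
S_{r,r'}(\alpha)\triangleq\int_0^\alpha\big(F_{r,r'}(\eta)-\overline F_{r,r'}\big)\dd\eta .
\]
This function is odd and $\frac{2\pi}m$-periodic in $\alpha$. It is symmetric and homogeneous of degree $-1$ in $(r,r')$. By Lemma \ref{lem:fold} it is strictly concave on $[0,\frac\pi m]$, and it vanishes at both ends. Therefore
\begin{equation}\label{eq:S}
S_{r,r'}>0\ \text{ on }(0,\tfrac\pi m),\qquad S_{r,r'}<0\ \text{ on }(-\tfrac\pi m,0)\cup(\tfrac\pi m,\tfrac{2\pi}m).
\end{equation}
With $a_j\triangleq4^{-j}\binom{2j}j$, the binomial series gives, for $t>1$,
\begin{equation}\label{eq:kappa}
\kappa_n(t)\triangleq\int_0^{2\pi}\frac{\cos n\theta}{|1-te^{i\theta}|}\dd\theta=2\pi\sum_{j\geqslant0}a_ja_{j+n}\,t^{-2j-n-1}.
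\end{equation}
Thus $\sup_\alpha|S_{1,t}(\alpha)|$ is $O(t^{-m-1})$ at infinity. It is bounded near $0$ and has at most a logarithmic singularity at $t=1$. It is therefore integrable for the measure $t\dd t$. This justifies the uses of dominated convergence and of Fubini's theorem below.

Let $R(\alpha)\triangleq\sup\{r:\Theta(r)>\alpha\}$. The angular mean of $\one_D$ is $\frac m\pi\int_0^{\pi/m}\one_{R(\alpha)\D}\dd\alpha$. The function $b(t)\triangleq\psi_\D(0)-\psi_\D(t)$ increases from $0$ to $2\pi$, and $b(t)\leqslant C\min(1,t^2)$. Splitting off the angular mean in \eqref{eq:psiF}, we find
\[
\psi_D(re^{i\Theta(r)})=\psi_D(0)-\Pi(r)+T(r),
\]
where
\begin{align*}
\Pi(r)&\triangleq\frac m\pi\int_0^{\pi/m}R(\alpha)\,b\Big(\frac r{R(\alpha)}\Big)\dd\alpha,\\
T(r)&\triangleq\int_0^\infty\Big(S_{r,r'}\big(\Theta(r')+\Theta(r)\big)+S_{r,r'}\big(\Theta(r')-\Theta(r)\big)\Big)r'\dd r' .
\end{align*}
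The integrand of $\Pi$ is at most $Cr$. We give it the value $0$ where $R=\infty$.

Suppose that $\rho\to0$ along a sequence of V-states. Dilate them by $1/\rho$. The troughs are then on the unit circle, and the angular velocities $\rho\Omega$ tend to $0$. By Helly's theorem, a subsequence of the dilated functions $\Theta$ converges pointwise, and the functions $R$ converge almost everywhere. From now on $\Theta,R,\Pi,T$ refer to the limit. The function $\Theta$ is non-increasing and equals $\frac\pi m$ on $[0,1]$. By Lemma \ref{lem:spike}, its limit $\gamma$ at infinity lies in $(0,\frac\pi m)$. Passing to the limit in \eqref{eq:V}, we obtain
\begin{equation}\label{eq:limit}
T(r)-T(1)=\Pi(r)-\Pi(1)\qquad\text{for all }r\geqslant1 .
\end{equation}

\emph{Step 2: the sign of $T$.} As $r\to\infty$ we have $\Pi(r)/r\to0$ and $T(r)/r\to\int_0^\infty S_{1,t}(2\gamma)\,t\dd t$. By \eqref{eq:limit} and \eqref{eq:S}, $\gamma=\frac\pi{2m}$. In particular $\Theta\geqslant\frac\pi{2m}$, so the first term in the integrand of $T$ is non-positive. The second term is antisymmetric in $(r,r')$, and it is non-positive for $r'>r$. Consequently
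\[
\int_0^LT(r)\,r\dd r\leqslant0\qquad\text{for all }L>0 .
\]
Now $T$ is bounded on $(0,1]$, and by \eqref{eq:limit} it is non-decreasing on $[1,\infty)$. It must therefore be non-positive on $[1,\infty)$, and we conclude that
\begin{equation}\label{eq:neg}
T(1)+\Pi(\infty)-\Pi(1)\leqslant0 .
\end{equation}

\emph{Step 3: the value at a trough.} The limiting patch is the union of the cone $\{\cos m\theta>0\}$ and of the $\mathfrak G$-invariant set $E$ defined in $\Sigma$ by $\frac\pi{2m}<\theta<\Theta(r)$. By monotone convergence,
\[
\Pi(\infty)-\Pi(1)=\frac m\pi\int_{\pi/2m}^{\pi/m}R(\alpha)\,\psi_\D\Big(\frac1{R(\alpha)}\Big)\dd\alpha .
\]
This is the potential on the unit circle of the angular mean $\overline{\one_E}$ of $\one_E$. On the other hand, $T(1)$ is the potential at $v=e^{i\pi/m}$ of $\frac12\sgn\cos m\theta+\one_E-\overline{\one_E}$, with the angular integration performed first. So \eqref{eq:neg} becomes
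\[
\int_0^\infty\int_0^{2\pi}\frac{\frac12\sgn\cos m\theta+\one_E(te^{i\theta})}{|v-te^{i\theta}|}\dd\theta\,t\dd t\leqslant0 .
\]
The numerator equals $\frac12$ in $\D$, and $\psi_\D(v)=4$. Dropping $\one_E$ outside $\D$ and rotating by $\frac\pi m$, we infer
\begin{equation}\label{eq:four}
4\leqslant\int_1^\infty\int_0^{2\pi}\frac{\sgn\cos m\theta}{|1-te^{i\theta}|}\dd\theta\,t\dd t=\frac4\pi\int_1^\infty\sum_{k\geqslant0}\frac{(-1)^k}{2k+1}\kappa_{(2k+1)m}(t)\,t\dd t .
\end{equation}
By \eqref{eq:kappa}, $\kappa_n(t)$ is positive and decreasing in $n$. The alternating sum is thus at most $\kappa_m(t)\leqslant\kappa_2(t)$. An induction based on $a_{n+1}=\frac{2n+1}{2n+2}a_n$ shows that
\[
\sum_{j=0}^{n-1}\frac{a_ja_{j+2}}{2j+1}=\frac{n(14n+13)}{9(n+1)}\,a_n^2,
\]
and $na_n^2\to\frac1\pi$ by Wallis' formula. Therefore
\[
\int_1^\infty\kappa_2(t)\,t\dd t=2\pi\sum_{j\geqslant0}\frac{a_ja_{j+2}}{2j+1}=\frac{28}9<\pi .
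\]
This contradicts \eqref{eq:four}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Global bifurcation}
We begin with the regularized problem.

\begin{proposition}\label{prop:delta}
Let $\Lambda_0\geqslant2$. For all small $\delta>0$ there is a compact connected set $\mathscr C^\delta\subset\mathbf X\times\R$ of admissible regular $\delta$-states, on which the maximum of the arc-chord constant is $\Lambda_0$. It contains exactly one point with $\varphi=0$, namely $(0,\lambda_1^\delta-\lambda_m^\delta)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:delta}]
We enlarge $M_0$ so that $|\lambda_1^\delta-\lambda_m^\delta|\leqslant M_0$ for all $\delta$. We take $\delta$ so small that $\lambda_1^\delta\geqslant M_0+1$ and that Proposition \ref{prop:reg} applies with $k=1$ and $M=M_0+\Lambda_0$.

\emph{Step 1: a map of the cone.} Let $\mathbf P\subset\mathbf X$ be the cone of functions which are non-negative on $[0,\frac\pi m]$. For $\varphi\in\mathbf P$, let $D$ and $z$ be associated with the truncation of $\varphi$ to $[-\pi,\pi]$. Put $\Lambda(\varphi)=\Lambda(D)$ if this defines an admissible domain, and $\Lambda(\varphi)=\infty$ otherwise. The function $1/\Lambda$ is continuous on $\mathbf P$. Indeed, the reciprocal of the arc-chord constant is continuous on immersed $C^1$ curves, and by \eqref{eq:geom} it tends to $0$ as $\ell\to\infty$.

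For $\Lambda(\varphi)<\infty$ and $\mu\geqslant0$, define
\[
w\triangleq|z|^2-\mu\big(\bar z\,\nabla\psi^\delta(z)+\lambda_1^\delta|z|^2\big).
\]
If $\mu>0$ and $\Omega=\lambda_1^\delta-\frac1\mu$, then $w=\mu\bar zW_\delta(z)$. We have
\begin{equation}\label{eq:Imw}
\operatorname{Im}w(s)=-\mu\,\partial_\theta\psi^\delta(z(s))=\mu\ell\int_0^{2\pi}K_\delta\big(z(s)-z(s')\big)|z(s')|^2\sin\varphi(s')\dd s',
\end{equation}
with $\varphi$ truncated. By Corollary \ref{cor:mono}, this is non-negative on $[0,\frac\pi m]$, and by symmetry it vanishes at both ends. Set
\[
q\triangleq\min\big\{\min|w|,\ w(0),\ w(\tfrac\pi m)\big\},\qquad q_0\triangleq\frac1{2(1+\Lambda_0)(\lambda_1^\delta+M_0)} .
\]
Let $\chi(\Lambda,q)\in[0,1]$ be continuous, equal to $1$ when $\Lambda\leqslant\Lambda_0$ and $q\geqslant q_0$, and equal to $0$ when $\Lambda\geqslant2\Lambda_0$ or $q\leqslant q_0/2$. On $[0,\frac\pi m]$ we define
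\[
\mathcal A(\mu,\varphi)\triangleq\chi(\Lambda,q)\arg w,\qquad\arg w\in[0,\pi],
\]
with $\mathcal A=0$ when $\chi=0$ or $\Lambda=\infty$. This function vanishes at both ends, so it extends to an element of $\mathbf P$. Where $\chi\ne0$ and $\mu$ is bounded, $w$ is bounded in $C^1$ and $|w|\geqslant q_0/2$. Hence $\mathcal A:[0,\infty)\times\mathbf P\to\mathbf P$ is completely continuous. Also $\mathcal A(0,\cdot)=0$.

\emph{Step 2: linearization.} At $\varphi=0$ we have $w=1$ and $\Lambda=\frac\pi2$. So for bounded $\mu$ and small $\varphi$, we have $\chi=1$ and $w=1+O(\|\varphi\|)$. By \eqref{eq:Imw},
\[
\mathcal A(\mu,\varphi)=\mu L\varphi+O(\|\varphi\|^2),\qquad L\varphi(s)\triangleq\int_0^{\pi/m}G_\delta(e^{is},e^{is'})\varphi(s')\dd s' .
\]
The operator $L$ is compact and symmetric, and it preserves $\mathbf P$ by Lemma \ref{lem:fold}. It has the eigenfunction $\sin ms$, with eigenvalue $\lambda_m^\delta>0$. Eigenfunctions for other eigenvalues are orthogonal to $\sin ms$, so they are not in $\mathbf P$. Theorem \ref{thm:dancer} provides an unbounded closed connected set $\mathcal S$ of fixed points, whose only point with $\varphi=0$ has $\mu=1/\lambda_m^\delta$.

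\emph{Step 3: removal of the cut-off.} Let $\mathcal F\triangleq\{\Lambda\leqslant\Lambda_0,\ q\geqslant q_0\}$. On $\mathcal S\cap\mathcal F$ we have $\mu>0$ and $\varphi=\arg w$. This means that $W_\delta$ is a positive multiple of $\nu=e^{i\varphi}z/|z|$, so $(D,\Omega)$ is a regular $\delta$-state. Lemma \ref{lem:Omega} gives $(\lambda_1^\delta+M_0)^{-1}\leqslant\mu\leqslant1$. Hence $\mathcal S\cap\mathcal F$ is compact. Moreover, Proposition \ref{prop:reg} and \eqref{eq:geom} give $q\geqslant2q_0$ on this set.

By Lemma \ref{lem:top}-(1), the component of $\mathcal S\cap\mathcal F$ containing $(1/\lambda_m^\delta,0)$ meets $\partial\mathcal F$. It can only do so where $\Lambda=\Lambda_0$. In the variables $(\varphi,\Omega)$, this component is the required set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:branch}]
Fix an integer $\Lambda_0\geqslant2$. By Proposition \ref{prop:reg} and Lemma \ref{lem:Omega}, the sets $\mathscr C^\delta$ lie in a fixed compact subset of $\mathbf X\times\R$. By Lemma \ref{lem:top}-(2), along a sequence $\delta\to0$ they converge to a compact connected set $\mathscr C(\Lambda_0)$. It consists of admissible domains, and it contains $(0,\Omega_m)$ and a point with $\Lambda=\Lambda_0$.

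Since $|\Psi^\delta-\Psi^0|\leqslant2\pi\delta$, all its points are V-states. By Lemma \ref{lem:Omega} they satisfy $|\Omega|\leqslant M_0$, and $\Omega=\Omega_m$ if $\varphi=0$. The arc-chord constants converge along any approximating sequence. So the bounds of Proposition \ref{prop:reg} pass to the limit for every $k$, in the form stated in (4). In particular the uniform and the $C^\infty$ topologies agree on $\mathscr C(\Lambda_0)$.

We let $\mathscr C_m$ be the union of the sets $\mathscr C(\Lambda_0)$. It is connected because they have a common point, and (3) follows from the continuity of $\Lambda$.
\end{proof}

\subsection{Overhanging}

\begin{proof}[Proof of Theorem \ref{thm:star}]
We may assume $D\ne\D$. By Lemma \ref{lem:core}, $\partial D$ lies in a fixed annulus, where the Euclidean distance is comparable to the distance in the coordinates $(\log r,\theta)$. By Lemmas \ref{lem:spike} and \ref{lem:core} and the monotonicity of $f$, we have $f(y)\geqslant cy$ on the whole interval $[0,\log\frac1\rho]$, at crests and at troughs.

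The angle $\theta$ is monotone along $\partial D$. Given two boundary points, consider the arc between them on which $\theta$ varies by $\Delta\leqslant\pi$. Its length is at most $\Delta+V$, where $V$ is the total variation of $\log r$ on the arc. If the arc contains no vertex, then $V$ is the difference of the values of $\log r$ at its ends. If it contains one vertex, then $V\leqslant\Delta/c$. If it contains more, then $\Delta\geqslant\frac\pi m$ and $V\leqslant2m\log\frac1{\rho_0}$. In each case the arc is at most $C$ times the chord.

This proves the bound on $\Lambda(D)$. The other assertions follow from Theorem \ref{thm:branch}-(3),(4).
\end{proof}

\subsection{Corners}

\begin{proof}[Proof of Theorem \ref{thm:corner}]
\textbf{(1)} After a dilation, \eqref{eq:H} holds for some $M$. There are $c,r_0>0$ such that, for each $x\in\partial D$, some unit vector $e$ satisfies $\nu\cdot e\geqslant c$ almost everywhere on $\partial D\cap\{|y-x|<r_0\}$. By \eqref{eq:W}, $W_h(x)\cdot e\geqslant c\log\frac1h-C$, uniformly in $x$. Lemma \ref{lem:growth} with $\delta=0$ then shows that $e_h$ converges uniformly on $\partial D$ to a continuous unit field $e_0$. Taking $h=|y-x|$ in \eqref{eq:flat}, we get
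\[
e_0(x)\cdot(y-x)=o(|y-x|)\qquad\text{as }y\to x\text{ in }\partial D .
\]
Hence each local Lipschitz graph of $\partial D$ is differentiable everywhere, with tangent orthogonal to $e_0$. Its derivative is therefore continuous.

\textbf{(2)} Let $K=|x|^{-\beta}$, let $x_0$ be the corner, and let $e_1,e_2$ be the directions of the two arcs. As $r\to0$, the sets $D_r\triangleq(D-x_0)/r$ converge in $L^1_{\rm loc}$ to a sector $U$ with sides $\R_+e_1$ and $\R_+e_2$. For a measurable set $E$, put
\[
u_E(\zeta)\triangleq\int_E\Big(K(\zeta-y)-\one_{\{|y|>1\}}\big(K(y)-\zeta\cdot\nabla K(y)\big)\Big)\dd y .
\]
The integrand is $O(|y|^{-2-\beta})$ at infinity, so $u_{D_r}\to u_U$ locally uniformly. The V-state equation says that, on bounded parts of $\partial D_r$, the function $u_{D_r}$ agrees with an affine function up to $O(r^\beta)$. These affine functions converge, because $\partial U$ contains three non-collinear points. Thus $u_U$ is affine along $\R_+e_1$.

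The derivative $\partial_{e_1}\one_U$ is $\pm\sin\alpha$ times the length measure on $\R_+e_2$. Therefore $\partial_{e_1}^2u_U(\zeta)=\pm\sin\alpha\int_0^\infty\partial_{e_1}K(\zeta-te_2)\dd t$, which is continuous near $e_1$ and must vanish at $e_1$. This gives
\[
0=\int_0^\infty\frac{(1-t\cos\alpha)\dd t}{(1-2t\cos\alpha+t^2)^{1+\beta/2}}=(\sin\alpha)^{1-\beta}J(\cot\alpha),\qquad J(c)\triangleq\int_{-c}^\infty\frac{(1-cu)\dd u}{(1+u^2)^{1+\beta/2}},
\]
where we substituted $t=\cos\alpha+u\sin\alpha$. Clearly $J>0$ on $(-\infty,0]$, and differentiation gives $J'(c)=(1-\frac1\beta)(1+c^2)^{-\beta/2}$. So $J$ has no zero if $\beta\geqslant1$. If $\beta<1$ it has exactly one, which is positive and is given by \eqref{eq:angle}.
\end{proof}

\section{Tools}\label{sec:tools}

\subsection{Bifurcation in cones}
We use the following case of a theorem of Dancer \cite{Dan}.

\begin{theorem}\label{thm:dancer}
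Let $\mathbf P$ be a closed cone in a Banach space $\mathbf X$, with $\mathbf P-\mathbf P=\mathbf X$. Let $\mathcal A:[0,\infty)\times\mathbf P\to\mathbf P$ be completely continuous, with $\mathcal A(0,\cdot)=0$ and $\mathcal A(\mu,\varphi)=\mu L\varphi+o(\|\varphi\|)$ uniformly for bounded $\mu$. Assume that $L$ is linear and compact, that $L\mathbf P\subset\mathbf P$, and that exactly one eigenvalue $\lambda>0$ of $L$ has an eigenvector in $\mathbf P$. Then the component of $(1/\lambda,0)$ in the closed set
\[
\{(\mu,\varphi):\varphi=\mathcal A(\mu,\varphi),\ \varphi\ne0\}\cup\{(1/\lambda,0)\}
\]
is unbounded.
\end{theorem}

The next two facts are classical, see \cite{Nad}.

\begin{lemma}\label{lem:top}
\leavevmode
\begin{enumerate}[(1)]
\item Let $\mathcal S$ and $\mathcal F$ be closed subsets of a metric space. If $\mathcal S$ is connected, $\mathcal S\not\subset\mathcal F$ and $\mathcal S\cap\mathcal F$ is compact, then every component of $\mathcal S\cap\mathcal F$ meets $\partial\mathcal F$.
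\item In a compact metric space, every sequence of nonempty compact connected sets has a subsequence which converges in the Hausdorff distance to a compact connected set.
\end{enumerate}
\end{lemma}

\subsection{Arc-chord domains}
By a theorem of Tukia \cite{Tuk}, see also \cite{Kov}, an $L$-bi-Lipschitz embedding of the unit circle into the plane extends to an $L'$-bi-Lipschitz homeomorphism of the plane, where $L'$ depends only on $L$.

\begin{lemma}\label{lem:ca}
Consider Jordan domains satisfying \eqref{eq:H} with a fixed $M$.
\begin{enumerate}[(1)]
\item There is $\kappa>0$ such that, for $x\in\partial D$ and $0<h\leqslant1$, both $D$ and its exterior contain a disc of radius $\kappa h$ lying in $x+h\D$.
\item If $x_n\in\partial D_n$ and $h_n\to0$, then a subsequence of $(D_n-x_n)/h_n$ converges in $L^1_{\rm loc}$ to the image $D_\infty$ of a half-plane under a bi-Lipschitz homeomorphism of the plane, and $0\in\partial D_\infty$.
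\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ca}]
The perimeter lies between $2$ and $4M^2$, so the parametrization of $\partial D$ with constant speed is uniformly bi-Lipschitz. Hence $D=\Xi(\D)$ with $\Xi$ uniformly bi-Lipschitz on the plane, and we may assume $\Xi(1)=x$. Property (1) holds for the disc and is transported by $\Xi$. For (2), apply the Arzel\`a--Ascoli theorem to the maps $\zeta\mapsto(\Xi_n(1+h_n\zeta)-x_n)/h_n$ and to their inverses.
\end{proof}

\end{document}
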